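\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\Comp}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lam}{\lambda}
\newcommand{\db}{\partial_{\bar z}}
\newcommand{\Ot}{\widetilde O}
\newcommand{\ls}{\lesssim}
\newcommand{\err}{\mathfrak e}
\newcommand{\re}{\operatorname{Re}}

\title[Finite time bubble towers]{Finite time bubble towers for the harmonic map heat flow into the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\Sigma$ be the unit disk, the round sphere, or a closed surface with two commuting reflections through a point. For every $n\ge1$, we first construct a smooth solution of the harmonic map heat flow from $\Sigma$ to the round $S^2$ which develops $n$ bubbles at one point at its first singular time $T<\infty$. The energy lost at that point is $4\pi n$. The finite time singularities constructed previously for this target carry one bubble at each singular point, and van der Hout proved that corotational solutions cannot carry more. Second, we determine the scales of the tower: the $j$-th one is asymptotic to a constant multiple of $(T-t)^{2j}|\log(T-t)|^{-4j/3-j(j-1)/2}$.
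\end{abstract}
\maketitle

\section{Introduction}
Let $\Sigma$ be a compact surface and $S^2$ the unit sphere. Suppose that $u:[0,T)\times\Sigma\to S^2$ is a smooth solution of the harmonic map heat flow which becomes singular at a finite time $T$. In this paper, we ask how many bubbles can form at a single singular point.

By the work of Struwe \cite{St} and Chang \cite{Ch}, $u$ continues as a global weak solution with non-increasing energy. Freire \cite{Fr} and, for rough boundary data, Wang \cite{Wa} proved that such a solution is unique. The energy which it loses at a singular point is carried by finitely many harmonic spheres, called bubbles; see \cite{Qi}, \cite{DT}, \cite{QT}, \cite{LW} and, for a decomposition along all times, \cite{JLS}. These theorems allow several bubbles at one point. This possibility is a main source of difficulty in the subject. For instance, the continuity theorem of \cite{RWW} for analytic targets assumes that it does not occur.

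To our knowledge, it has not been known whether it does occur in finite time for the target $S^2$. The singular solutions of Chang, Ding and Ye \cite{CDY} and of Rapha\"el and Schweyer \cite{RS1}, \cite{RS2} have one bubble. D\'avila, del Pino and Wei \cite{DPW} obtained simultaneous blow-up at several points, with one bubble at each. For corotational maps, van der Hout \cite{vdH} proved that a second bubble is impossible; see also \cite{BHH}, \cite{Sa} and \cite{Ki}. Topping \cite{To} found a tower of two bubbles at infinite time, for a warped metric on $S^2\times S^2$.\footnote{For a product target, one can of course put a singular solution in each factor.} Towers are also known for the energy critical heat equation at infinite time \cite{PMW} and for equivariant wave maps in finite time \cite{JK}, \cite{KP}.

We show that any number of bubbles can form. The mechanism is absent from the corotational class. A bubble $\lam_1/z$ and a background $z$ are each equivariant, but for different circle actions, so $|z+\lam_1/z|^2$ contains an angular term $2\lam_1\cos2\vartheta$. Because of this term, a shrinking bubble exerts a force of size $\lam_1|\lam_1'|$ at its own center. That force can collapse a second, much smaller bubble. The first bubble is in turn the background of the second, which therefore drives a third, and so on.

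The proof does not invert the linearized flow around the tower. First, since all the bubbles are holomorphic, the maximum principle bounds $\db u$ and its time derivative across all scales at once. Second, Cauchy's formula turns these bounds into an approximation of $u$ and $u_t$ by a rational map and its time derivative. This reduces the inner dynamics to ordinary differential equations. Third, we analyze the region $|z|\sim\sqrt{T-t}$ by a Hermite expansion. Finally, a topological argument selects $n+2$ parameters in the initial data.

The Bochner formula for $\db u$ and its use for almost holomorphic flows come from \cite{LY} and \cite{SW}; see also \cite{HLS}. The combination of Hermite expansions and topological selection follows the method of \cite{BK} and \cite{MZ}. The law for the outermost scale goes back to \cite{BHK}, \cite{RS2} and \cite{DPW}.

Throughout, $B_\rho=\{z\in\Comp:|z|<\rho\}$, and $\Sigma$ is one of the following.
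\begin{itemize}
\item The flat disk $\bar B_1$.
\item A closed Riemannian surface with a group of isometries $\mathbb Z_2\times\mathbb Z_2$ which, in some local conformal coordinate $z$, is generated by $z\mapsto-z$ and $z\mapsto\bar z$. The round sphere and the rectangular tori are examples.
\end{itemize}
In the second case we multiply the coordinate and the metric by constants, so that the chart contains $B_5$ and the metric is $\Gamma^{-1}|dz|^2$ with $\Gamma(0)=1$. By symmetry, $\Gamma=1+O(|z|^2)$. In the first case $\Gamma=1$. We identify $S^2$ with $\Comp\cup\{\infty\}$ and write $w$ for the stereographic coordinate of $u$. With $\Delta=4\partial_z\db$, the flow is
\begin{equation}\label{flow}
w_t=\Gamma\left(\Delta w-\frac{8\bar w\,w_zw_{\bar z}}{1+|w|^2}\right).
\end{equation}
If $\Sigma=\bar B_1$, we impose the boundary condition $w=z$ on $\partial B_1$.

We have two main results. The first is the existence of towers of every height.

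\begin{thm}\label{1stThm}
Let $n\ge1$. For every sufficiently small $T>0$, there is a smooth solution $u:[0,T)\times\Sigma\to S^2$ of the harmonic map heat flow with the following properties as $t\to T$.
\begin{enumerate}
\item The maps $u(t,\cdot)$ converge in $C^\infty_{loc}(\Sigma\setminus\{0\})$ to a map $u_T$, and
\[
\tfrac12|du(t,\cdot)|^2\,dv\rightharpoonup\tfrac12|du_T|^2\,dv+4\pi n\,\delta_0 .
\]
\item There are positive functions $\lam_1(t),\dots,\lam_n(t)$, with $\lam_1\to0$ and $\lam_{j+1}/\lam_j\to0$, such that each $u(t,\lam_j(t)\,\cdot)$ converges in $C^\infty_{loc}(\Comp\setminus\{0\})$ to a harmonic sphere of degree one.
\end{enumerate}
\end{thm}

\begin{rem}
The boundary data on $\partial B_1$ is corotational and independent of time, and our solutions satisfy
\begin{equation}\label{sym}
w(t,-z)=-w(t,z),\qquad w(t,\bar z)=\overline{w(t,z)}.
\end{equation}
Thus the theorem of \cite{vdH} fails when rotational symmetry is replaced by two reflections. By composition, Theorem \ref{1stThm} also gives towers in every target which contains a totally geodesic round two-sphere.
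\end{rem}

The second result describes the tower. Let $s_j=(-1)^{j-1}$. Given $\lam_1,\dots,\lam_n>0$, define rational functions by
\begin{equation}\label{Fdef}
F_{n+1}=0,\qquad \frac1{F_j}=\frac z{\lam_j}+s_{j+1}F_{j+1},
\end{equation}
and let
\[
U_\lam=z+F_1=z+\cfrac{\lam_1}{z-\cfrac{\lam_1\lam_2}{z+\cfrac{\lam_2\lam_3}{z-\cdots}}}.
\]

\begin{thm}\label{2ndThm}
Put $\sigma=T-t$ and $\tau=|\log(T-t)|$. The solution and the scales in Theorem \ref{1stThm} can be chosen so that
\begin{equation}\label{profile}
\dist\big(u(t,z),U_{\lam(t)}(z)\big)\le C\tau\sigma\,(|z|+\lam_n(t))\quad\text{for }|z|\le\sqrt\sigma,
\end{equation}
and, for some $a_\infty>0$ and as $t\to T$,
\begin{equation}\label{rates}
\lam_1=(a_\infty+o(1))\frac{\sigma^2}{\tau^{4/3}},\qquad
\lam_j=(1+o(1))\frac{\lam_1^j}{j!\,(4\tau)^{j(j-1)/2}}.
\end{equation}
\end{thm}

\begin{rem}
The rate of $\lam_1$ is the second of the quantized rates in \cite{BHK} and \cite{RS2}. We use it because it makes the errors in the equations for the inner scales small by a power of $T-t$. We do not claim that the towers are stable, and we do not construct towers whose outer bubble has the first rate $\sigma\tau^{-2}$.
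\end{rem}

We keep the notation $\sigma,\tau$, and set
\[
\tau_0=|\log T|,\qquad \delta=\tau_0^{-1/4},\qquad y=z/\sqrt\sigma .
\]
Constants in $O(\cdot)$ and $\ls$ depend only on $n$, $\Sigma$ and the number of derivatives taken. We write $\Ot(Q)$ for $O(\tau^CQ)$. A prime denotes $d/dt$. We always assume that $T$ is small, and in Sections 2--5, $o(1)$ tends to zero as $T\to0$, uniformly in the other variables. Derivatives and integrals in the chart are Euclidean. Finally, $\chi$ is a fixed radial cut-off function with $0\le\chi\le1$, equal to one on $B_1$ and supported in $B_2$.

\section{Rational towers and controlled solutions}
In this section, we collect the basic tools, choose the initial data and state the main estimate, Proposition \ref{MainProp}.

For tangent vectors at $w$, let $\la X,Y\ra=\re(X\bar Y)/(1+|w|^2)^2$, and let $|X|$ be the corresponding norm. It is comparable to the absolute value wherever $w$ is bounded. The connection along $u$ is $D=d-2\bar w\,dw/(1+|w|^2)$. Consider the sections $b=w_{\bar z}$, $\psi=w_t$ and $\dot b=D_tb$ of $u^*TS^2$. Equation \eqref{flow} gives
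\begin{equation}\label{first}
\psi=4\Gamma D_zb,\qquad \dot b=D_{\bar z}\psi .
\end{equation}

\begin{lem}\label{Bochner}
Let $s=b$ or $s=\dot b$. Wherever $s\ne0$ in $B_1$,
\[
(\partial_t-\Gamma\Delta)(\Gamma^{1/2}|s|)\le C(1+|b|^2)|s|+C|h|,
\]
where $h=0$ if $s=b$, while for $s=\dot b$,
\begin{equation}\label{source}
|h|\ls|\nabla u||\psi|^2+|\psi||\nabla u|(|b|+|Db|)+|b|\big(|D\psi||\nabla u|+|\psi||D\nabla u|\big).
\end{equation}
\end{lem}
\begin{proof}
By \eqref{first}, $D_ts=4D_{\bar z}(\Gamma D_zs)+h$, with $h=0$ for $s=b$ and
\[
h=[D_t,D_{\bar z}]\psi+4D_{\bar z}\big(\Gamma[D_t,D_z]b\big)
\]
for $s=\dot b$. These commutators are parallel bilinear expressions in $\psi$ and $\nabla u$, which gives \eqref{source}.

Write $\Gamma=e^{2\phi}$. The connection $\tilde D_z=D_z-\phi_z$, $\tilde D_{\bar z}=D_{\bar z}+\phi_{\bar z}$ is unitary, and
\[
[\tilde D_{\bar z},\tilde D_z]=-2|\partial_zu|^2+2|b|^2-2\phi_{z\bar z}.
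\]
If $\tilde\Delta$ is its Laplacian, then $\tilde s=e^\phi s$ satisfies
\[
D_t\tilde s=4\Gamma\tilde D_{\bar z}\tilde D_z\tilde s+e^\phi h
=\Gamma\big(\tilde\Delta-4|\partial_zu|^2+4|b|^2-\Delta\phi\big)\tilde s+e^\phi h .
\]
Now use Kato's inequality and discard the term $-4|\partial_zu|^2$.
\end{proof}

Let $u^\flat$ be the map $w=z$ if $\Sigma=\bar B_1$. Otherwise, let it be $w=z/\chi(z/2)$, extended by $\infty$. We use two standard regularity facts for smooth solutions.
\begin{enumerate}
\item[(R1)] Suppose that $u$ has sufficiently small oscillation on a backward parabolic cylinder of radius $\rho$, cut off at $t=0$. Then $\rho^k|\nabla^ku|\le C_k$ on the cylinder of half the radius. If the cylinder reaches $t=0$, then $C_k$ depends also on bounds for $\rho^l|\nabla^lu(0,\cdot)|$. See \cite[Chapter VII]{LSU}.
\item[(R2)] Suppose that $u(0,\cdot)=u^\flat$ outside $B_{1/2}$ and that the initial energy is bounded by a fixed constant. Then, for a uniform short time and as long as $u$ exists, all its derivatives are uniformly bounded on $\Sigma\setminus B_{5/8}$. In particular, $u-u^\flat=O(t)$ in $C^1$ there. This follows from the local energy inequality and $\eps$-regularity; see \cite{St} and \cite{Ch}.
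\end{enumerate}
We also use interior estimates for linear parabolic systems on the cylinders in (R1), with the same convention at $t=0$.

Next, we describe the maps $U=U_\lam$. Define the reference scales
\[
\mu_1=\sigma^2\tau^{-4/3},\qquad \mu_j=\frac{\mu_1^j}{j!\,(4\tau)^{j(j-1)/2}},
\]
and assume that
\begin{equation}\label{near}
|\lam_j/\mu_j-1|\le1/10\qquad(1\le j\le n).
\end{equation}
Put $\lam_{-1}=\infty$, $\lam_0=1$, $\lam_{n+1}=\mu_{n+1}=0$ and $\eps_j=\lam_j/\lam_{j-1}$. Up to powers of $\tau$, we have $\lam_j\approx\sigma^{2j}$ and $\eps_j\approx\sigma^2$ for $1\le j\le n$. We cover $\bar B_1$ by
\[
\Omega_1=\{\mu_1/2\le|z|\le1\},\qquad \Omega_i=\{\mu_i/2\le|z|\le2\mu_{i-1}\}\quad(2\le i\le n+1).
\]

We need two families of coordinates on the target:
\begin{equation}\label{charts}
w_1=W_1=w,\qquad w_{i+1}=\frac{s_{i+1}}{w_i},\qquad W_{i+1}=\frac{s_{i+1}}{W_i-s_iz/\lam_{i-1}}.
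\end{equation}
The $w_i$ differ from $w$ by rotations of $S^2$, and the $W_i$ are the steps of the continued fraction algorithm. We have $w_i=N_i(W_i)$, where $N_i$ is a M\"obius transformation. Its matrix is a polynomial in $z/\lam_0,\dots,z/\lam_{i-2}$, and equals $I+O(|z|/\lam_{i-2})$ for $|z|\le\lam_{i-2}$. By \eqref{Fdef}, the $W_i$-coordinate of $U$ is
\[
V_i=F_i+s_iz/\lam_{i-1}.
\]
Let $U_i=N_i(V_i)$ be its $w_i$-coordinate.

Let $\xi_k=\lam_k\partial_{\lam_k}U$, and let $\xi_k^{(i)}=\lam_k\partial_{\lam_k}U_i$ be the component of this vector field in the coordinate $w_i$. Define
\[
\Xi_k=\min\left\{\frac{|z|}{\lam_k},\ \frac{\lam_k}{|z|},\ \frac{\lam_k\lam_{k-1}^2}{|z|^3}\right\}.
\]
Direct integration gives
\begin{equation}\label{Xint}
\int_{B_1}\Xi_k\ls\lam_k\lam_{k-1},\qquad \int_{B_1}(|z|+\mu_n)\,\Xi_k\ls\tau\lam_k\lam_{k-1}^2 .
\end{equation}

\begin{lem}\label{Tower}
The functions $V_i$, $U_i$ and $\xi_k^{(i)}$ are holomorphic and uniformly bounded on $\Omega_i$. On $\bar B_1$, $|\nabla^lU|\ls(|z|+\mu_n)^{-l}$ and $|\xi_k|\ls\Xi_k$.
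\end{lem}
\begin{proof}
Downward induction in \eqref{Fdef} gives, for $j\le n$,
\begin{equation}\label{Fexp}
F_j=\frac{\lam_j}z\left(1+O\Big(\frac{\lam_j\lam_{j+1}}{|z|^2}\Big)\right)\qquad\text{for }|z|\ge\sqrt\sigma\,\mu_j .
\end{equation}
So $V_i$ and $U_i$ are bounded and holomorphic on $\Omega_i$, even after its inner radius is halved and its outer radius doubled. Cauchy's estimates bound $\nabla^lU$.

Next, $\lam_k\partial_{\lam_k}F_k=F_k^2z/\lam_k$, and $\partial_{\lam_k}F_i=s_iF_i^2\,\partial_{\lam_k}F_{i+1}$ for $i<k$. Hence
\begin{equation}\label{ratio}
\xi_{k+1}=s_k\eps_{k+1}^{-1}F_{k+1}^2\,\xi_k .
\end{equation}
If $k\ge i-1$, then $N_i$ does not depend on $\lam_k$, and on $\Omega_i$,
\begin{equation}\label{xiexp}
\xi_k^{(i)}=\pm\big(1+O(|z|/\lam_{i-2})\big)F_i^2\cdots F_k^2\,\frac z{\lam_k},
\end{equation}
where the product is empty for $k=i-1$. If $k\le i-2$, then only $N_i$ depends on $\lam_k$, and $|\xi_k^{(i)}|\ls|z|/\lam_k$. Together with \eqref{Fexp}, this gives $|\xi_k|\ls\Xi_k$.
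\end{proof}

Define
\[
R=\sqrt\sigma\,\tau^{-4},\qquad \Theta=e^{-|z|^2/4R^2}\chi(2y),\qquad M_{jk}=\int\Theta\,\la\xi_j,\xi_k\ra .
\]
The following computation is proved in Appendix A. The entry $M_{j,j-1}$ is the coupling described in the introduction, and the signs $s_j$ were chosen to make it negative.

\begin{lem}\label{Gram}
We have $M_{11}=\lam_1^2(3\pi\tau+O(\log\tau))$, and for $2\le j\le n$,
\[
M_{jj}=\lam_j^2\big(4\pi\tau+O(\log\tau)\big),\qquad M_{j,j-1}=\lam_j^2\Big(-\pi\frac{\eps_{j-1}}{\eps_j}+O(1)\Big).
\]
For all $j$ and all $k\notin\{j-1,j\}$, $M_{jk}=O(\lam_j^2)$.
\end{lem}

We measure the scales by
\[
x_1=\log\frac{\lam_1}{\mu_1},\qquad x_j=\log\frac{4\tau j\,\eps_j}{(j-1)\eps_{j-1}}\quad(2\le j\le n).
\]
The vector $x$ is obtained from $(\log(\lam_j/\mu_j))_j$ by a fixed invertible linear map. Let $k_j(x)=2je^{-(x_1+\dots+x_j)}$ and $k_0=0$, and define
\[
\Phi_1=2-k_1,\qquad \Phi_j=-k_j+2k_{j-1}-k_{j-2}\quad(2\le j\le n).
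\]
For bounded $x$,
\begin{equation}\label{Phi}
\Phi_j(x)=2j(1-e^{-x_j})+O(|x_1|+\dots+|x_{j-1}|).
\end{equation}
Thus we can fix small constants $\eta_n\gg\dots\gg\eta_1>0$, depending only on $n$, so that on the box $\{|x_i|\le2\eta_i\}$ both \eqref{near} and the following hold:
\begin{equation}\label{out}
\operatorname{sgn}(x_j)\,\Phi_j(x)\ge\eta_j/4\qquad\text{if }|x_j|\ge\eta_j/4 .
\end{equation}

We now choose the initial data. Let $\varphi(y)=\frac3{16}\bar y(|y|^2-8)$. Given $p\in[-1,1]^{n+2}$, choose $\lam(0)$ so that $x_j=\eta_jp_j$ for $j\le n$. With $y=z/\sqrt T$, set
\begin{align*}
P&=T^{3/2}\big(\tau_0^{-1/3}\varphi(y)+\tau_0^{-2/3}(p_{n+1}y+p_{n+2}\bar y)\big),\\
w(0,\cdot)&=z+\chi(4z)\big(F_1+(1-\chi(\tau_0y))P\big)\quad\text{on }B_1,
\end{align*}
and extend by $u^\flat$. This is a smooth map into $S^2$ with uniformly bounded energy. It equals $U_{\lam(0)}$ for $|z|\le\sqrt T/\tau_0$, and on the rest of $B_1$,
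\begin{equation}\label{data}
|\nabla^k(w(0,\cdot)-U_{\lam(0)})|\ls\tau_0^{-1/3}(T+|z|^2)|z|^{1-k}.
\end{equation}
The data is harmonic near $\partial B_1$, so all compatibility conditions hold if $\Sigma=\bar B_1$. The solution $u$ is smooth, depends continuously on $p$, and exists as long as its gradient is bounded. By uniqueness, it satisfies \eqref{sym}.

We define the scales of $u(t,\cdot)$ successively by \eqref{charts} and
\[
\lam_j(t)=\frac1{2\pi i}\oint_{|z|=\mu_j}W_j\,dz .
\]
They are real by \eqref{sym}. Set
\[
\kappa_j=-\sigma\lam_j'/\lam_j,\qquad f_j=W_j-V_j,\qquad f=f_1=w-U .
\]
By \eqref{Fexp}, $\oint_{|z|=\mu_j}V_j\,dz=2\pi i\lam_j$. Hence the two meanings of $\lam(0)$ agree. The $f_j$ are odd, and for $j\le n$,
\begin{equation}\label{match}
\oint_{|z|=\mu_j}f_j\,dz=0,\qquad f_{j+1}=s_{j+1}\Big(\frac1{F_j+f_j}-\frac1{F_j}\Big).
\end{equation}

To describe the solution outside the tower, define functions on $\Comp$ by
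\[
Y=\chi(4z)(1-\chi(z/\sigma))f,\qquad Y(t,z)=\sigma^{3/2}Z(\tau,y).
\]
Let $\norm{\cdot}$ be the $L^2$ norm for the measure $(4\pi)^{-1}e^{-|y|^2/4}dy$. The self-adjoint operator $\mathcal L=\Delta-\frac12y\cdot\nabla+\frac32$ has eigenvalue $(3-k)/2$ on Hermite polynomials of degree $k$. By \eqref{sym}, there is an orthogonal decomposition
\[
Z=\alpha y+\beta\bar y+A\varphi+Z_0+Z_-,
\]
where $\alpha,\beta,A$ are real, $Z_0$ is a combination of $y^3$, $\bar y^3$ and $y(|y|^2-8)$, and $Z_-$ contains the degrees $k\ge5$. Put
\[
a=\tau^{1/3}A,\qquad X=(x_1/\eta_1,\dots,x_n/\eta_n,\ \tau^{2/3}\alpha,\ \tau^{2/3}\beta).
\]

We say that $u$ is \emph{controlled} on $[0,t_*]$, where $t_*<T$, if it is smooth there, each $W_i$ is finite on $\Omega_i$, each $\lam_j$ is positive, and at all these times:
\begin{enumerate}
\item[(C1)] $|f_i|\le\delta^{1/2}$ on $\Omega_i$, for $1\le i\le n+1$;
\item[(C2)] $|\kappa_j|\le\tau^{1/2}$ for $j\le n$, and $|\psi|\le\tau(|z|+\sigma^2)^{-1/2}$ for $|z|\le\sqrt\sigma$;
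\item[(C3)] $\norm Z\le\delta$;
\item[(C4)] $|X_i|\le2$, for $1\le i\le n+2$.
\end{enumerate}
At $t=0$ we have $\Vert Z-T^{-3/2}P\Vert\ls\tau_0^{-2}$, and so
\begin{equation}\label{init}
X=p+o(1),\qquad A=\tau_0^{-1/3}+O(\tau_0^{-2}),\qquad \norm{Z_0}+\norm{Z_-}\ls\tau_0^{-2}.
\end{equation}
Also $b=\psi=0$ for $|z|<\sqrt T/\tau_0$ at $t=0$, so $\kappa_j(0)=0$. With \eqref{data}, this shows that (C1)--(C4) hold strictly at $t=0$.

Let $\err=\tau^{-1/3}+\mathbf 1_{\{t\le T/\tau_0\}}$. The second term allows for an initial layer, whose length in the variable $\tau$ is at most $2/\tau_0$.

\begin{prop}\label{MainProp}
Suppose that $u$ is controlled on $[0,t_*]$. Then on this interval $|du|\ls\mu_n^{-1}$, the inequalities in {\rm(C1)--(C3)} are strict, and
\begin{gather}
a=1+o(1),\qquad \frac{da}{d\tau}=O(\err/\tau),\qquad \kappa_j=a\,k_j(x)+O(\err),\label{laws}\\
\frac{dX_i}{d\tau}=X_i+O(\tau^{-1/6})\qquad(i=n+1,\,n+2).\label{unstable}
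\end{gather}
\end{prop}

The proof occupies the next two sections, in which $u$ is assumed to be controlled.

\section{Interior estimates for the flow near a tower}
In this section, we show that $u$ and $u_t$ are close to $U$ and $U_t$. Let
\[
\ell=\min\{|z|+\mu_n,\sqrt\sigma\}.
\]
Since $U_t=-\sigma^{-1}\sum\kappa_k\xi_k$, Lemma \ref{Tower} and (C2) give
\begin{equation}\label{Ut}
|U_t|\ls\tau^{1/2}\sigma^{-1}\min\{1,\lam_1/|z|\},\qquad |\lam_1'|\ls\sigma\tau^{-5/6}.
\end{equation}
On $\Omega_1$, equation \eqref{flow} becomes
\begin{equation}\label{feq}
f_t-\Gamma(\Delta f+\mathcal B\,\db f)=-U_t,\qquad \mathcal B=-\frac{8\bar ww_z}{1+|w|^2}.
\end{equation}

First, we bound the antiholomorphic derivative.

\begin{lem}\label{bLem}
We have $|\nabla^ku|\ls\ell^{-k}$ on $B_{3/4}$. Moreover,
\begin{gather}
|\nabla^kf|+\sigma|\nabla^kf_t|+\sigma|\nabla^kw_t|\ls\delta\sigma^{(3-k)/2}\qquad\text{for }\tfrac12\le|y|\le4,\label{annulus}\\
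|b|\ls\delta(\sigma+|z|^2)\ \text{ on }B_1,\qquad \ell|Db|\ls\sigma+|z|^2\ \text{ on }B_{1/2}.\label{bbound}
\end{gather}
\end{lem}
\begin{proof}
By (C1), $\dist(u,U)=o(1)$. Also $\ell|\nabla U|\ls1$, and $\ell^2|U_t|=o(1)$ by \eqref{Ut}. Hence $u$ has small oscillation on cylinders of radius $c\ell$, for a small fixed $c$. On such a cylinder, $\sigma$, $\tau$ and $\ell$ change by bounded factors. The first claim follows from (R1) and \eqref{data}.

We may therefore regard \eqref{feq} as a linear equation whose coefficients and their spatial derivatives are bounded at scale $\ell$. Where $|y|$ is comparable to one, (C3) bounds the root mean square of $f$ by $C\delta\sigma^{3/2}$. Since $U_t$ is holomorphic there, \eqref{Ut} gives $\sigma|\nabla^kU_t|\ls\tau^{-5/6}\sigma^{(3-k)/2}$. Interior estimates and \eqref{data} now give \eqref{annulus}.

Next, consider the regions $\{|y|\le1\}$ and $\{|y|\ge3,\ |z|\le1\}$. In both, $q=\big|4\sigma-|z|^2\big|$ is smooth and comparable to $\sigma+|z|^2$, and
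\[
|(\partial_t-\Gamma\Delta)q|=4|\Gamma-1|\ls q .
\]
So, for a large constant $C_2$, the function $C_1\delta e^{C_2t}q$ is a strict supersolution of the inequality for $\Gamma^{1/2}|b|$ in Lemma \ref{Bochner}, provided that it is at most one. For large $C_1$ it exceeds $\Gamma^{1/2}|b|$ on the initial and lateral boundaries, by \eqref{data}, \eqref{annulus} and (R2). Since $\delta$ is small, there is no first point of contact. Together with \eqref{annulus}, this proves the bound for $|b|$. The bound for $|Db|$ follows from interior estimates for the linear equation $D_tb=4D_{\bar z}(\Gamma D_zb)$.
\end{proof}

If $g$ is bounded, even and supported in $\bar B_1$, then its Cauchy transform is
\begin{equation}\label{Cauchy}
\mathcal Cg(z)=\frac1\pi\int\frac{g(\zeta)}{z-\zeta}\,dA(\zeta)=\frac z\pi\int\frac{g(\zeta)}{z^2-\zeta^2}\,dA(\zeta).
\end{equation}
It is odd and continuous, $\db\mathcal Cg=g$, and $|\mathcal Cg|\ls|z|\log(e/|z|)\sup|g|$ on $\bar B_1$. We use this to estimate the operator $\db$ on the tower. Let $\Omega_i'=\Omega_i\cap\bar B_{\sqrt\sigma}$.

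\begin{lem}\label{Linear}
There is $\delta_0>0$, depending only on $n$, with the following property. Let $h_i$ be odd $C^1$ functions on $\Omega_i'$, $1\le i\le n+1$, with $|\db h_i|\le K$, and with $|h_1|\le K\sqrt\sigma$ on $|z|=\sqrt\sigma$. Suppose that, for $j\le n$,
\begin{gather}
\Big|\oint_{|z|=\mu_j}h_j\,dz\Big|\le K\mu_j^2,\label{L1}\\
\big|h_{j+1}-s_j(z/\lam_j)^2h_j\big|\le\delta_0|h_j|+K\mu_j\qquad\text{on }\Omega_j\cap\Omega_{j+1}.\label{L2}
\end{gather}
Then $|h_i|\ls K\tau\ell$ on $\Omega'_i$.
\end{lem}
\begin{proof}
By \eqref{Cauchy}, $h_i=H_i+O(K\tau\ell)$, where $H_i$ is odd, continuous on $\Omega_i'$ and holomorphic in its interior. Let $\rho_0=\sqrt\sigma$ and $\rho_j=\mu_j$ for $j\ge1$. For $1\le j\le n$, let $m_j\rho_j$ be the root mean square of $h_j$ on $|z|=\rho_j$. Put $m_0=K$ and $m_{n+1}=0$. By the hypotheses, the root mean square of $h_j$ on $|z|=\rho_{j-1}$ is $O((m_{j-1}+K)\rho_{j-1})$.

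We split the Fourier series of $h_j$ on $|z|=\rho_j$ into three parts; only odd frequencies occur.
\begin{itemize}
\item The positive frequencies of $H_j$ decrease at least by the factor $\rho_j/\rho_{j-1}$ from the radius $\rho_{j-1}$ to the radius $\rho_j$. So those of $h_j$ contribute $O((m_{j-1}+K\tau)\rho_j)$.
\item The frequency $-1$ contributes $O(K\rho_j)$, by \eqref{L1}.
\item By \eqref{L2}, the frequencies $\le-3$ are bounded by a constant times the negative frequencies of $h_{j+1}$, plus $O((\delta_0m_j+K)\rho_j)$. The negative frequencies of $H_{j+1}$ decrease at least by the factor $\rho_{j+1}/\rho_j$ from the radius $\rho_{j+1}$ to the radius $\rho_j$. They vanish if $j=n$.
\end{itemize}
For small $\delta_0$, we obtain
\[
m_j\ls m_{j-1}+(\rho_{j+1}/\rho_j)^2m_{j+1}+K\tau .
\]
Induction gives $m_j\ls K\tau+o(1)\max_km_k$. Hence $m_j\ls K\tau$ for all $j$.

Summing the Laurent series of $H_i$ proves the lemma for $2\rho_i\le|z|\le\rho_{i-1}/2$. By \eqref{L2}, it follows that $|H_j|\ls K\tau\rho_j$ on both circles $|z|=2\rho_j$ and $|z|=\rho_j/2$. The maximum principle bounds $H_j$ between them, and then \eqref{L2} bounds $h_{j+1}$ there. Finally, we apply the maximum principle to $H_1$ on $\rho_0/2\le|z|\le\rho_0$.
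\end{proof}

\begin{lem}\label{fLem}
We have $|f_i|+|w_i-U_i|\ls\tau\sigma\ell$ on $\Omega_i'$, and $|f|\ls\delta|z|$ for $\sqrt\sigma\le|z|\le1$. In particular, $|w|\ls|z|$ for $\sigma\le|z|\le1$.
\end{lem}
\begin{proof}
Since $V_i$ and $N_i$ are holomorphic in $z$,
\begin{equation}\label{dbf}
\db f_i=\frac{\partial N_i^{-1}}{\partial w}(w_i)\,\db w_i .
\end{equation}
Thus $|\db f_i|\ls\sigma$ on $\Omega_i'$. By \eqref{match}, \eqref{Fexp} and (C1), $f_{j+1}=s_j(z/\lam_j)^2f_j(1+o(1))$ on $\Omega_j\cap\Omega_{j+1}$. In view of \eqref{annulus}, Lemma \ref{Linear} applies with $K=C\sigma$. This proves the first claim, because $w_i-U_i=N_i(V_i+f_i)-N_i(V_i)$.

For the second, let $g=\db f$ on the annulus $\sqrt\sigma\le|z|\le1$, and $g=0$ elsewhere. Then $|g|\ls\delta|z|^2$, so $|\mathcal Cg|\ls\delta|z|$ by \eqref{Cauchy}. The holomorphic function $(f-\mathcal Cg)/z$ is $O(\delta)$ on both boundary circles, by \eqref{annulus} and (R2). Hence it is $O(\delta)$ on the annulus.
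\end{proof}

Next, we repeat the argument for the time derivative.

\begin{lem}\label{tLem}
We have $|\partial_t(w_i-U_i)|\ls\tau^6\ell$ on $\Omega_i'$.
\end{lem}
\begin{proof}
The section $\psi$ solves the linearization of \eqref{flow}. By (C2), \eqref{annulus}, \eqref{data} and interior estimates,
\[
|\psi|+\ell|D\psi|\ls\tau(|z|+\sigma^2)^{-1/2}\ls\tau\min\{\sigma^{-1},\ell^{-1/2}\}\qquad\text{on }B_{\sqrt\sigma}.
\]
With Lemma \ref{bLem}, this bounds the right hand side of \eqref{source} by $C\tau^2\ell^{-2}$. Also, $|\dot b|=|D_{\bar z}\psi|\ls1$ on $|z|=\sqrt\sigma$ by \eqref{annulus}, and $|\dot b|\ls\tau_0^2$ at $t=0$ by \eqref{data}.

Let $L=\log(1+|z|^2/\mu_n^2)$. Then $0\le L\ls\tau$, $|L_t|\ls\sigma^{-1}$, and
\[
\Delta(L+\tfrac12L^2)\ge\Delta L+|\nabla L|^2=\frac4{|z|^2+\mu_n^2}.
\]
Since $\tau'=\sigma^{-1}$, the function $q=\tau^2(\tau^3-L-\frac12L^2)$ is comparable to $\tau^5$ and satisfies
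\[
(\partial_t-\Gamma\Delta-C)q\ge c\,\tau^2\ell^{-2}\qquad\text{on }B_{\sqrt\sigma},
\]
for any fixed $C$ once $T$ is small. By Lemma \ref{Bochner}, a large multiple of $q$ is a barrier for $\Gamma^{1/2}|\dot b|$. Therefore $|\dot b|\ls\tau^5$ on $B_{\sqrt\sigma}$.

We apply Lemma \ref{Linear} to $h_i=\partial_tf_i$, with $K=C\tau^5$. Differentiating \eqref{dbf} gives
\[
|\db h_i|\ls|\dot b|+|b|\big(|\psi|+\tau^{1/2}\sigma^{-1}\big)\ls\tau^5 .
\]
The bound on $|z|=\sqrt\sigma$ is in \eqref{annulus}. By Stokes' theorem, the derivative of $\oint_{|z|=\rho}f_j\,dz$ in $\rho$ is $O(\rho\sup|\db f_j|)$. So the first identity in \eqref{match} gives
\[
\Big|\oint_{|z|=\mu_j}h_j\,dz\Big|\ls|\mu_j'|\mu_j\sigma\ls\mu_j^2 .
\]
On $\Omega_j\cap\Omega_{j+1}$, the second identity gives
\[
h_{j+1}=\frac{s_jh_j}{(F_j+f_j)^2}+O(|f_j||\partial_tF_j|)=s_j(z/\lam_j)^2h_j(1+o(1))+O(\tau^{3/2}\mu_j).
\]
Thus $|\partial_tf_i|\ls\tau^6\ell$. The lemma follows from
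\[
|\partial_t(w_i-U_i)|\ls|\partial_tf_i|+\tau^{1/2}\sigma^{-1}|f_i|.\qedhere
\]
\end{proof}

\section{Evolution equations for the scales}
In this section, we first express the $\kappa_j$ through one number $g(t)$, which depends only on $Y$. Next, we compute $g$ from the Hermite expansion and prove Proposition \ref{MainProp}.

Let $G_\theta=(4\pi\theta)^{-1}e^{-|z|^2/4\theta}$, and define
\[
\Lambda_\theta(h)=-\re\int h\,\db G_\theta,\qquad g(t)=\Lambda_{R^2}(Y(t,\cdot))=\re\int G_{R^2}\,\db Y .
\]

\begin{lem}\label{Mod}
We have
\[
\kappa_1=-\frac{4\sigma g}{3\tau\lam_1}+O(\tau^{-1/3}),\qquad \kappa_j=\frac j{j-1}e^{-x_j}\kappa_{j-1}+O(\tau^{-1/3})\quad(2\le j\le n).
\]
\end{lem}
\begin{proof}
Take a partition of unity $\{\omega_i\}$ subordinate to $\{\Omega_i\}$, with $|\nabla\omega_i|\ls\ell^{-1}$. On $\Omega_i$, let $\zeta_j^{(i)}$ be the section of $u^*TS^2$ whose component in the coordinate $w_i$ is $\xi_j^{(i)}$. Put $\zeta_j=\sum_i\omega_i\zeta_j^{(i)}$.

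Since $\xi_j^{(i)}$ is holomorphic, $|D_{\bar z}\zeta_j^{(i)}|\ls|b|\,\Xi_j$. On $\Omega_i\cap\Omega_{i+1}$, the sections $\zeta_j^{(i)}$ and $\zeta_j^{(i+1)}$ differ by the factor $U_i^2/w_i^2=1+O(\tau\sigma\ell)$. Hence
\[
|D_{\bar z}\zeta_j|\ls\tau\sigma\,\Xi_j\qquad\text{on }B_{\sqrt\sigma}.
\]
By (C2), $|\Gamma^{-1}-1||\psi|\ls\ell$ on this disk. So Lemmas \ref{fLem} and \ref{tLem} and \eqref{Ut} give
\[
\Gamma^{-1}\la\psi,\zeta_j\ra=\la U_t,\xi_j\ra+O(\tau^6\ell\,\Xi_j),
\]
where the two products are taken at $u$ and at $U$ respectively. Now pair the equation $\Gamma^{-1}\psi=4D_zb$ with $\Theta\zeta_j$ and integrate by parts. We get
\begin{equation}\label{system}
\sum_kM_{jk}\kappa_k=4\sigma\int\la b,\Theta_{\bar z}\zeta_j\ra+O\Big(\sigma\int\Theta\,(\tau\sigma^2+\tau^6\ell)\,\Xi_j\Big).
\end{equation}

Suppose that $j\ge2$. We have $|b||\nabla\Theta|\ls\sigma|z|R^{-2}=\Ot(|z|)$. By \eqref{Xint}, the right hand side of \eqref{system} is
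\[
\Ot(\sigma^3\lam_j\lam_{j-1}+\sigma\lam_j\lam_{j-1}^2)=\Ot(\sigma\lam_j^2).
\]
Lemma \ref{Gram} and (C2) then give
\[
4\pi\tau\kappa_j-\pi\frac{\eps_{j-1}}{\eps_j}\kappa_{j-1}=O(\tau^{1/2}\log\tau).
\]
By the definition of $x_j$, this is the second claim.

Suppose that $j=1$. The error in \eqref{system} is $O(\tau\sigma^3\lam_1R+\tau^6\sigma\lam_1R^2)=O(\lam_1^2)$, by the choice of $R$. For $2\sigma\le|z|\le\sqrt\sigma/2$, we have in the coordinate $w$
\[
b=\db Y,\qquad \Theta_{\bar z}=-\pi zG_{R^2},\qquad \frac{\zeta_1}{(1+|w|^2)^2}=\frac{\lam_1}z(1+O(\sigma)).
\]
On $B_{2\sigma}$, $|b|+|\db Y|\ls\tau\sigma$. So this disk contributes $\Ot(\sigma^2\lam_1)$ to both $\int\la b,\Theta_{\bar z}\zeta_1\ra$ and $\lam_1g$. For $|z|\ge\sqrt\sigma/2$, the Gaussian is smaller than every power of $\sigma$. Hence
\[
\int\la b,\Theta_{\bar z}\zeta_1\ra=-\pi\lam_1g+\Ot(\sigma^2\lam_1).
\]
By Lemma \ref{Gram}, $3\pi\tau\kappa_1=-4\pi\sigma g/\lam_1+O(\tau^{1/2}\log\tau)$.
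\end{proof}

\begin{lem}\label{Outer}
Equation \eqref{unstable} holds, and
\begin{gather}
\frac{dA}{d\tau}=\frac{\lam_1'}{6\sigma}+O(\sigma^{1/5}),\qquad \norm{Z_0}\ls\tau_0^{-2},\qquad \norm{Z_-}\ls\tau^{-5/6},\label{modes}\\
g=-\tfrac32\sigma A+O(\sigma\tau^{-1/3}\err).\label{gA}
\end{gather}
\end{lem}
\begin{proof}
First, we claim that
\begin{equation}\label{Yeq}
\begin{gathered}
Y_t-\Delta Y=-\frac{\lam_1'}z+S_1+S_2,\\
|S_1|\ls\frac{\tau\sigma}{|z|}\mathbf 1_{B_{2\sigma}},\qquad |S_2|\ls\sigma(1+|y|)^3 .
\end{gathered}
\end{equation}
Indeed, \eqref{feq} can be written as
\[
f_t-\Delta f=-U_t+\mathcal B\,\db f+(1-\Gamma^{-1})w_t .
\]
Let $\sigma\le|z|\le1/2$. By Lemmas \ref{bLem} and \ref{fLem}, $|\mathcal B|\ls|z|/\ell\ls1+|y|$ and $|w_t|\ls|Db|\ls(\sigma+|z|^2)/\ell$. By \eqref{Fexp} and \eqref{xiexp},
\[
U_t-\lam_1'/z=\Ot(\sigma^{-1}\lam_1^2\lam_2|z|^{-3})=\Ot(\sigma^4).
\]
So these terms are included in $S_2$. The terms created by the outer cut-off are $O(\sigma^{-1/2})$ and supported in $|z|\ge1/4$, so they are also included in $S_2$. For $\sigma\le|z|\le2\sigma$, Lemma \ref{fLem} and interior estimates for \eqref{feq} give $|f|+\sigma|\nabla f|\ls\tau\sigma^2$. Hence the terms created by the inner cut-off, including $\chi(z/\sigma)\lam_1'/z$, satisfy the bound for $S_1$.

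Second, we project. In self-similar variables, \eqref{Yeq} reads
\[
Z_\tau=\mathcal LZ-\frac{\lam_1'}{\sigma}\cdot\frac1y+\sigma^{-1/2}(S_1+S_2).
\]
Let $H^{-1}$ be the dual of the Gaussian space $H^1$. By the Sobolev inequality on the unit disk, $1/y\in H^{-1}$ and
\[
\Vert\sigma^{-1/2}S_1\Vert_{H^{-1}}\ls\Vert\sigma^{-1/2}S_1\Vert_{L^{4/3}(dy)}\ls\tau\sigma^{1/4}.
\]
Also $\Vert\sigma^{-1/2}S_2\Vert\ls\sigma^{1/2}$. By \eqref{Ut}, the whole source is $O(\tau^{-5/6})$ in $H^{-1}$. Thus $\alpha_\tau-\alpha$ and $\beta_\tau-\beta$ are $O(\tau^{-5/6})$, which gives \eqref{unstable}.

The Gaussian moments of $|y|^2$, $|y|^4$ and $|y|^6$ are $4$, $32$ and $384$. So $\bar y(|y|^2-8)$ has squared norm $128$, and its product with $1/y$ is $-4$. The coefficient of $\varphi$ in $1/y$ is therefore $-1/6$, which gives the equation for $A$. The other three cubic modes have angular frequencies different from that of $1/y$. Hence $\norm{dZ_0/d\tau}\ls\sigma^{1/5}$. Since $\norm{\nabla Z_-}^2\ge\frac52\norm{Z_-}^2$,
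\[
\frac12\frac d{d\tau}\norm{Z_-}^2\le-\frac25\norm{\nabla Z_-}^2+C\tau^{-5/6}\norm{\nabla Z_-}\le-\frac12\norm{Z_-}^2+C\tau^{-5/3}.
\]
With \eqref{init}, this proves \eqref{modes}.

Third, we compute $g$. Let $t_0=\max\{0,t-\sigma\}$ and $\theta(s)=R(t)^2+t-s$. Duhamel's formula gives
\[
g(t)=\Lambda_{\theta(t_0)}(Y(t_0,\cdot))+\int_{t_0}^t\Lambda_{\theta(s)}\big((Y_t-\Delta Y)(s,\cdot)\big)\,ds .
\]
Since $|\nabla G_\theta|\ls|z|\theta^{-1}G_\theta$, the three terms in \eqref{Yeq} contribute at most
\[
C\int_{R^2}^{2\sigma}\big(\sigma\tau^{-5/6}\theta^{-1}+\tau\sigma^3\theta^{-2}+\sigma\theta^{-1/2}\big)\,d\theta\ls\sigma\tau^{-5/6}\log\tau .
\]
The functional $\Lambda_\theta$ annihilates all angular frequencies except $-1$, and hence the terms $\alpha y$ and $Z_0$. The polynomial $\sigma^{3/2}\varphi(y)=\frac3{16}\bar z(|z|^2-8\sigma)$ solves the heat equation. So $\Lambda_{\theta(t_0)}$ sends its value at time $t_0$ to $-\frac32(\sigma-R^2)$. Also, $A(t_0)=A(t)+O(\tau^{-5/6})$.

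If $t\ge T/2$, then $T-t_0=2\sigma$ and $\sigma\le\theta(t_0)\le2\sigma$. By the Cauchy--Schwarz inequality, the remaining terms of $Y(t_0,\cdot)$ contribute $O(\sigma|\beta|+\sigma\norm{Z_-})=O(\sigma\tau^{-2/3})$.

If $t\le T/2$, then $t_0=0$, and $P$ contributes $-\frac32\sigma A(t)+O(\sigma\tau^{-2/3})$. On $B_{1/4}$, the difference $Y(0,\cdot)-P$ is $O(T\tau_0^{-1/3}|z|)$ and is supported in $|z|\le2\sqrt T/\tau_0$. It contributes at most
\[
CT\tau_0^{-1/3}\min\{1,\ T^2\tau_0^{-4}t^{-2}\}\ls\sigma\tau^{-1/3}\err .
\]
The contribution from $|z|\ge1/4$ is smaller than every power of $T$. This proves \eqref{gA} in both cases.
\end{proof}

\begin{proof}[Proof of Proposition \ref{MainProp}]
Since $\lam_1=\sigma^2\tau^{-4/3}e^{x_1}$, Lemma \ref{Mod} and \eqref{gA} give $\kappa_1=2ae^{-x_1}+O(\err)$. By induction, $\kappa_j=ak_j(x)+O(\err)$. Next, by \eqref{modes},
\[
\frac{dA}{d\tau}=-\frac{\kappa_1\lam_1}{6\sigma^2}+O(\sigma^{1/5})=-\frac A{3\tau}+O(\tau^{-4/3}\err).
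\]
Thus $da/d\tau=O(\err/\tau)$, and $a=1+O(\tau_0^{-1/3})$ by \eqref{init}. This proves \eqref{laws}, and \eqref{unstable} is part of Lemma \ref{Outer}.

The gradient bound follows from Lemma \ref{bLem} and (R2). Lemma \ref{fLem} gives $|f_i|\ls\delta$, so (C1) is strict. By \eqref{laws}, $|\kappa_j|\ls1$. By \eqref{Ut} and Lemma \ref{tLem}, $|\psi|\ls\tau^{1/2}(|z|+\sigma^2)^{-1/2}$ for $|z|\le\sqrt\sigma$. So (C2) is strict. Finally, (C4), \eqref{modes} and $A=a\tau^{-1/3}$ give $\norm Z\ls\tau_0^{-1/3}$, so (C3) is strict.
\end{proof}

\section{Proof of Theorem \ref{1stThm}}
First, we find $p$ for which the solution is controlled up to time $T$. Put $\kappa_0=0$. By the definition of $x$,
\begin{equation}\label{xeq}
\frac{dx_1}{d\tau}=2-\kappa_1+\frac4{3\tau},\qquad \frac{dx_j}{d\tau}=-\kappa_j+2\kappa_{j-1}-\kappa_{j-2}+\frac1\tau\quad(j\ge2).
\end{equation}
Suppose that $u$ is controlled. By Proposition \ref{MainProp}, $X$ changes by $o(1)$ during the layer $t\le T/\tau_0$. After the layer, $dx/d\tau=\Phi(x)+o(1)$. Thus, by \eqref{out} and \eqref{unstable}, each $|X_i|$ is then increasing whenever $|X_i|\ge1/4$. Consequently, once $\pm X_i>1/2$, we have $\pm X_i>0$ for as long as $u$ remains controlled.

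Let $Q=[-1,1]^{n+2}$. Define $O_i^\pm$ to be the set of $p\in Q$ for which there is $t<T$ such that $u$ is controlled on $[0,t]$, (C4) is strict on $[0,t]$, and $\pm X_i(t)>1/2$. These sets are open in $Q$, by Proposition \ref{MainProp} and continuous dependence. By the previous paragraph, $O_i^+\cap O_i^-=\emptyset$. By \eqref{init}, $O_i^\pm$ contains the face $\{p_i=\pm1\}$. Hence the continuous function
\[
d_i(p)=\dist(p,Q\setminus O_i^+)-\dist(p,Q\setminus O_i^-)
\]
has sign $\pm$ on that face. By the Poincar\'e--Miranda theorem, the $d_i$ have a common zero $p$. For each $i$, at least one of the two distances is zero, so both vanish at $p$. Thus $p$ lies in none of the sets $O_i^\pm$.

Fix this $p$. Let $I$ be the set of $t\in[0,T)$ such that $u$ is controlled on $[0,t]$ and $\max_i|X_i|\le1/2$ there. Then $0\in I$. The set $I$ is closed in $[0,T)$, because the bound $|du|\ls\mu_n^{-1}$ prevents a singularity before $T$. If $t\in I$, then (C1)--(C4) hold strictly on a slightly longer interval. On that interval $\max_i|X_i|\le1/2$, by the choice of $p$. Therefore $I=[0,T)$.

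Second, we identify the bubbles. By \eqref{near}, $\lam_1\to0$ and $\lam_{j+1}/\lam_j\to0$ as $t\to T$. By \eqref{Fexp}, $U_j(\lam_jz)\to1/z$ locally uniformly on $\Comp\setminus\{0\}$. By Lemma \ref{fLem}, the same is true of $w_j(t,\lam_jz)$, and by Lemma \ref{bLem} the convergence is smooth. Since $w_j$ differs from $w$ by a fixed rotation, this proves (2).

Finally, we compute the energy. On compact subsets of $B_1\setminus\{0\}$, both $w$ and $\db w$ stay bounded as $t\to T$, so $w$ is bounded in $W^{1,4}_{loc}$ there. With (R2), this shows that energy does not concentrate away from the origin. By $\eps$-regularity \cite{St}, $u(t,\cdot)$ converges smoothly on $\Sigma\setminus\{0\}$.

Let $J_u$ be the Jacobian of $u$. The Euclidean energy density of $u$ as a map into the unit sphere is $J_u+8|b|^2$. By \eqref{Fdef}, $U$ has degree $n+1$, and by \eqref{Fexp}, $\int_{|z|>\sqrt\sigma}J_U=4\pi+O(\sigma)$. Apply Stokes' theorem to the geodesic homotopy between $u$ and $U$ on $B_{\sqrt\sigma}$, and use \eqref{annulus} on the boundary. This gives
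\[
\int_{B_{\sqrt\sigma}}J_u=\int_{B_{\sqrt\sigma}}J_U+O(\sigma)=4\pi n+O(\sigma).
\]
For $\sqrt\sigma\le\rho\le1/4$, the interior $L^2$ estimate for $\db$, Lemma \ref{fLem} and \eqref{bbound} give
\[
\int_{B_{2\rho}\setminus B_\rho}|\nabla w|^2\ls\int_{B_{4\rho}\setminus B_{\rho/2}}\big(|\db w|^2+\rho^{-2}|w|^2\big)\ls\rho^2 .
\]
Summing over dyadic annuli, we see that the energy of $u(t,\cdot)$ in $B_\rho$ is $4\pi n+O(\rho^2)$ for $\sqrt\sigma\le\rho\le1/4$. Letting $t\to T$ and then $\rho\to0$ proves (1). \qed

\section{Proof of Theorem \ref{2ndThm}}
Let $u$ be the solution found in Section 5. Estimate \eqref{profile} follows from Lemma \ref{fLem}. In the rest of this section, $o(1)$ refers to $t\to T$.

By \eqref{laws}, $da/d\tau$ is integrable, so $a$ tends to a limit $a_\infty>0$. Let $\tilde x=(x_1-\log a_\infty,x_2,\dots,x_n)$. Then $\tilde x$ is bounded and $\kappa_j=k_j(\tilde x)+o(1)$. By \eqref{xeq}, $d\tilde x/d\tau=\Phi(\tilde x)+o(1)$.

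We show by induction that $\tilde x_j\to0$. If this holds for all smaller indices, then \eqref{Phi} gives
\[
\frac{d\tilde x_j}{d\tau}=2j(1-e^{-\tilde x_j})+o(1).
\]
Fix $\eps>0$. If $|\tilde x_j|\ge\eps$ at a sufficiently late time, then $|\tilde x_j|$ increases at a rate bounded from below ever after. This contradicts boundedness, so $\tilde x_j\to0$. Therefore
\[
\frac{\lam_1}{\mu_1}\to a_\infty,\qquad \eps_j=(1+o(1))\frac{j-1}{4\tau j}\,\eps_{j-1}\quad(j\ge2).
\]
It follows that $\eps_j=(1+o(1))\lam_1/(j(4\tau)^{j-1})$. Since $\lam_j=\eps_1\cdots\eps_j$, we obtain \eqref{rates}. \qed

\appendix
\section{}
\begin{proof}[Proof of Lemma \ref{Gram}]
Write $\vartheta=\arg z$, and recall that $\Theta$ is radial.

First, consider the diagonal. For $\lam_j\le|z|\le\lam_{j-1}$, \eqref{Fexp} and \eqref{xiexp} give
\[
|\xi_j|^2=\frac{\lam_j^2}{|z|^2}\Big(1+O\Big(\frac{\lam_j}{|z|}+\frac{|z|}{\lam_{j-1}}\Big)\Big).
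\]
The integral of $\Xi_j^2$ over the rest of $B_1$ is $O(\lam_j^2)$. Hence $M_{11}=2\pi\lam_1^2(\log(R/\lam_1)+O(1))$, and $M_{jj}=2\pi\lam_j^2(|\log\eps_j|+O(1))$ for $j\ge2$. These logarithms are $\frac32\tau+O(\log\tau)$ and $2\tau+O(\log\tau)$.

Second, consider the entries for which size estimates suffice. If $k>j$, then
\[
|M_{jk}|\ls\int_{B_1}\Xi_j\Xi_k\ls\tau\lam_j\lam_k=\Ot(\sigma^2\lam_j^2).
\]
If $k\le j-3$, then $\Xi_k\le|z|/\lam_k$ and \eqref{Xint} give $|M_{jk}|\ls\tau\lam_j\lam_{j-1}^2/\lam_k=\Ot(\sigma^2\lam_j^2)$.

Third, let $k=j-2\ge1$. Note that $\lam_j\lam_{j-1}^2/\lam_{j-2}=\Ot(\lam_j^2)$. Since $\Xi_j\Xi_{j-2}\le\lam_j/\lam_{j-2}$, the disk $|z|\le\sqrt\sigma\mu_{j-1}$ contributes $\Ot(\sigma\lam_j^2)$. Outside this disk, \eqref{ratio} and \eqref{Fexp} give
\[
\la\xi_j,\xi_{j-2}\ra=-\frac{\lam_j}{\lam_{j-2}}|\xi_{j-1}|^2\big(\cos4\vartheta+\Ot(\sigma)\big).
\]
This region is covered by the $\Omega_i$ with $i\le j$. On each of them, $\xi_{j-1}^{(i)}$ is a monomial in $z$ times $1+\Ot(\sigma^2)$, by \eqref{xiexp}, and
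\[
|U_i|^2=\lam_i^2|z|^{-2}+|z|^2\lam_{i-1}^{-2}+\Ot(\sigma^2).
\]
So $|\xi_{j-1}|^2$ is a radial function times $1+\Ot(\sigma^2)$, and the leading term integrates to zero. Since $\int_{B_1}|\xi_{j-1}|^2\ls\tau\lam_{j-1}^2$, we get $M_{j,j-2}=\Ot(\sigma\lam_j^2)$.

Finally, let $k=j-1$, and put $z=\lam_kv$. Outside the annulus $\sigma^{4/3}\le|v|\le\sigma^{-4/3}$, the integral of $\Xi_k\Xi_j$ is $O(\lam_k^2\eps_j\sigma^{8/3})=O(\lam_j^2)$. On this annulus, the relative error for $F_j$ in \eqref{Fexp} is $\Ot(\sigma^{10/3})$, and $N_k$ distorts the spherical metric by a factor $1+\Ot(\sigma^{8/3})$. Both errors are $O(\eps_j)$. Let
\[
H=1/F_k=v+O(\eps_j/|v|).
\]
Then $V_k=1/H+s_k\eps_kv$ and $\lam_k\partial_{\lam_k}V_k=v/H^2$. Together with \eqref{ratio}, this gives
\[
\la\xi_j,\xi_k\ra=s_k\eps_j\frac{|\xi_k|^2}{|v|^2}\big(\cos2\vartheta+O(\eps_j)\big),\qquad
\frac{|\xi_k|}{|v|}=\frac{1+O(\eps_j)}{|H|^2+|1+s_k\eps_kvH|^2}.
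\]
Put $E=\eps_j+\eps_k^2(|v|^2+|v|^{-2})$, which is small on the annulus. Since $\eps_j\ls\eps_k$, the last denominator equals
\[
(1+|v|^2)\Big(1+\frac{2s_k\eps_k|v|^2\cos2\vartheta}{1+|v|^2}+O(E)\Big).
\]
Therefore,
\[
\la\xi_j,\xi_k\ra=\frac{\eps_j}{(1+|v|^2)^2}\Big(s_k\cos2\vartheta-\frac{4\eps_k|v|^2\cos^22\vartheta}{1+|v|^2}+O(E)\Big).
\]
We integrate this against $\Theta\lam_k^2\,dA(v)$ over the annulus. The first term gives zero. The third gives $O(\lam_k^2\eps_j(\eps_j+\tau\eps_k^2))=O(\lam_j^2)$. For the second, note that $|z|\ls\sigma^{2/3}$, so $\Theta=1+\Ot(\sigma^{1/3})$, and that
\[
\int_\Comp\frac{4|v|^2\cos^22\vartheta}{(1+|v|^2)^3}\,dA(v)=4\pi\int_0^\infty\frac{r^3\,dr}{(1+r^2)^3}=\pi .
\]
Hence $M_{j,j-1}=-\pi\lam_{j-1}^2\eps_j\eps_{j-1}+O(\lam_j^2)$. Since $\lam_{j-1}^2\eps_j=\lam_j^2/\eps_j$, the lemma follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BHK} J. B. van den Berg, J. Hulshof and J. R. King, \emph{Formal asymptotics of bubbling in the harmonic map heat flow}, SIAM J. Appl. Math. 63 (2003).
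\bibitem{BHH} M. Bertsch, R. van der Hout and J. Hulshof, \emph{Energy concentration for 2-dimensional radially symmetric equivariant harmonic map heat flows}, Commun. Contemp. Math. 13 (2011).
\bibitem{BK} J. Bricmont and A. Kupiainen, \emph{Universality in blow-up for nonlinear heat equations}, Nonlinearity 7 (1994).
\bibitem{Ch} K.-C. Chang, \emph{Heat flow and boundary value problem for harmonic maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 6 (1989).
\bibitem{CDY} K.-C. Chang, W.-Y. Ding and R. Ye, \emph{Finite-time blow-up of the heat flow of harmonic maps from surfaces}, J. Differential Geom. 36 (1992).
\bibitem{DPW} J. D\'avila, M. del Pino and J. Wei, \emph{Singularity formation for the two-dimensional harmonic map flow into $S^2$}, Invent. Math. 219 (2020).
\bibitem{DT} W. Ding and G. Tian, \emph{Energy identity for a class of approximate harmonic maps from surfaces}, Comm. Anal. Geom. 3 (1995).
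\bibitem{Fr} A. Freire, \emph{Uniqueness for the harmonic map flow from surfaces to general targets}, Comment. Math. Helv. 70 (1995).
\bibitem{HLS} Y. He, Z. Li and C. Song, \emph{Refined analysis on finite-time singularities of almost-holomorphic harmonic map flow}, arXiv:2610.34132.
\bibitem{vdH} R. van der Hout, \emph{On the nonexistence of finite time bubble trees in symmetric harmonic map heat flows from the disk to the 2-sphere}, J. Differential Equations 192 (2003).
\bibitem{JK} J. Jendrej and J. Krieger, \emph{Concentric bubbles concentrating in finite time for the energy critical wave maps equation}, preprint, 2025.
\bibitem{JLS} J. Jendrej, A. Lawrie and W. Schlag, \emph{Continuous in time bubble decomposition for the harmonic map heat flow}, arXiv:2304.05927.
\bibitem{Ki} T. Kim, \emph{No bubble trees for the $1$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions}, arXiv:2608.22447.
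\bibitem{KP} J. Krieger and J. M. Palacios, \emph{Long finite time bubble trees for two co-rotational wave maps}, arXiv:2602.22825.
\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'ceva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., 1968.
\bibitem{LW} F. Lin and C. Wang, \emph{Energy identity of harmonic map flows from surfaces at finite singular time}, Calc. Var. Partial Differential Equations 6 (1998).
\bibitem{LY} Q. Liu and Y. Yang, \emph{Rigidity of the harmonic map heat flow from the sphere to compact K\"ahler manifolds}, Ark. Mat. 48 (2010).
\bibitem{MZ} F. Merle and H. Zaag, \emph{Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$}, Duke Math. J. 86 (1997).
\bibitem{PMW} M. del Pino, M. Musso and J. Wei, \emph{Existence and stability of infinite time bubble towers in the energy critical heat equation}, Anal. PDE 14 (2021).
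\bibitem{Qi} J. Qing, \emph{On singularities of the heat flow for harmonic maps from surfaces into spheres}, Comm. Anal. Geom. 3 (1995).
\bibitem{QT} J. Qing and G. Tian, \emph{Bubbling of the heat flows for harmonic maps from surfaces}, Comm. Pure Appl. Math. 50 (1997).
\bibitem{RS1} P. Rapha\"el and R. Schweyer, \emph{Stable blowup dynamics for the 1-corotational energy critical harmonic heat flow}, Comm. Pure Appl. Math. 66 (2013).
\bibitem{RS2} P. Rapha\"el and R. Schweyer, \emph{Quantized slow blow-up dynamics for the corotational energy-critical harmonic heat flow}, Anal. PDE 7 (2014).
\bibitem{RWW} M. Rupflin, A. Waldron and S. Woodward, \emph{Topping's conjecture for solutions of harmonic map flow with isolated bubbles}, arXiv:2610.13746.
\bibitem{Sa} D. Samuelian, \emph{On blow-up trees for the harmonic map heat flow from $B^2$ to $S^2$}, arXiv:2507.23583.
\bibitem{SW} C. Song and A. Waldron, \emph{Harmonic map flow for almost-holomorphic maps}, arXiv:2009.07242.
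\bibitem{St} M. Struwe, \emph{On the evolution of harmonic mappings of Riemannian surfaces}, Comment. Math. Helv. 60 (1985).
\bibitem{To} P. Topping, \emph{An example of a nontrivial bubble tree in the harmonic map heat flow}, in Harmonic morphisms, harmonic maps, and related topics, Chapman \& Hall/CRC, 2000.
\bibitem{Wa} L. Wang, \emph{Harmonic map heat flow with rough boundary data}, arXiv:1010.3313.
\end{thebibliography}

\end{document}
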